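\documentclass[12pt,leqno]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defin}[thm]{Definition}
\newtheorem*{remark}{Remark}
\newtheorem*{question}{Question}
\newcommand{\N}{\mathbb N}
\newcommand{\abs}[1]{\lvert#1\rvert}
\newcommand{\norm}[1]{\lVert#1\rVert}
\newcommand{\Bignorm}[1]{\Bigl\lVert#1\Bigr\rVert}
\newcommand{\eps}{\varepsilon}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\DeclareMathOperator{\supp}{supp}

\title[Invariant subspaces and unconditional bases]{On invariant subspaces in a space with an unconditional basis}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We construct a superreflexive Banach space $X$ with an unconditional basis on which every bounded operator is a compact perturbation of a diagonal operator. If the scalars are real, then every non-scalar operator on $X$, or on any infinite-dimensional closed subspace of $X$, has a non-trivial hyperinvariant subspace. If the scalars are complex, then every operator on $X$ has a non-trivial closed invariant subset.
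\end{abstract}
\maketitle

\section{Introduction}

An infinite-dimensional Banach space has the \emph{invariant subspace property} if every bounded operator on it has a non-trivial closed invariant subspace. P.~Enflo \cite{E} found the first separable space without this property. C.~J.~Read \cite{R85,R89} showed that it fails in every separable space with a complemented copy of $\ell_1$ or $c_0$. V.~Lomonosov \cite{L} conjectured that adjoint operators, and in particular all operators on reflexive spaces, do have invariant subspaces, and Th.~Schlumprecht and V.~G.~Troitsky \cite{ST} proved that Read's operator is not a counterexample. Very recently the conjecture was refuted by an operator on Hilbert space, due to Claude \cite{C}. That construction has been carried over to real Hilbert space \cite{B} and to $L_p$, $1<p<\infty$ \cite{MG}. It remains to understand on which reflexive spaces the conjecture is true.

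The basic examples of separable spaces with the invariant subspace property are the space of S.~A.~Argyros and R.~G.~Haydon \cite{AH}, on which every operator is scalar plus compact, and the reflexive space of S.~A.~Argyros and P.~Motakis \cite{AM}, all of whose infinite-dimensional closed subspaces have the property. Both spaces are hereditarily indecomposable. Spaces with an unconditional basis lie at the other extreme, since every bounded sequence acts on them as a diagonal operator. By Read's result and the theorem of James, such a space can have the invariant subspace property only if it is reflexive. To our knowledge no example has been known.

In this note we construct one over the real field. For either choice of scalars we define a superreflexive space $X$ with a $1$-unconditional basis on which \emph{every operator is diagonal plus compact}, so that the Calkin algebra of $X$ is $\ell_\infty/c_0$ (Theorem~\ref{T:diag}). In the real case we then show that \emph{every non-scalar operator on every infinite-dimensional closed subspace of $X$ has a non-trivial hyperinvariant subspace} (Theorem~\ref{T:real}). In the complex case we show that every operator on $X$ has a non-trivial closed invariant subset (Theorem~\ref{T:complex}). For Hilbert space a negative answer to the latter problem is announced in \cite{BCNV}.

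The closest earlier result is due to W.~T.~Gowers and B.~Maurey \cite{G,GM97}, who obtained a space with an unconditional basis on which every operator is diagonal plus strictly singular. As far as we know, it has been open whether ``strictly singular'' can be replaced with ``compact''. The difference matters here. A strictly singular operator need not have invariant subspaces \cite{R99}, and the hereditarily indecomposable space of Gowers and Maurey does carry strictly singular operators which are not compact \cite{AS}.

We use several known ideas. The coding of special sequences goes back to B.~Maurey and H.~P.~Rosenthal \cite{MR} and to \cite{GM93}. Section~\ref{S:types} adapts the entropy method by which E.~Odell and Th.~Schlumprecht \cite{OS} distorted Hilbert space, see also \cite{M}. Section~\ref{S:inv} combines Lomonosov's fixed point argument \cite{L} with a positivity argument which is due to A.~Simoni\v c \cite{Si} in Hilbert space and to A.~Atzmon, G.~Godefroy and N.~J.~Kalton \cite{AG,AGK} in Banach spaces. The new part is the norm of Section~\ref{S:space}. It contains none of the weighted averaging operations of \cite{S,GM93}, which make some block sequences much larger than others. Its special sequences are built from probability vectors of infinitely many types, and each type has its own exponent of convexity.

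The positivity argument needs real scalars, and we have not been able to decide the following.

\begin{question}
Is there a complex Banach space with an unconditional basis which has the invariant subspace property? Is the complex version of $X$ such a space?
\end{question}

We use the following notation. The space of finitely supported scalar sequences is $c_{00}$, and $(e_k)$ is its unit vector basis. Products, powers, moduli and inequalities of sequences are taken coordinatewise, and $\sum x$ stands for $\sum_k x(k)$. For $E\subseteq\N$ we denote by $Ex$ the restriction of $x$ to $E$. We write $E<E'$ if every element of $E$ is smaller than every element of $E'$, and $x<y$ if $\supp x<\supp y$; vectors $x_1<x_2<\dots$ are called \emph{successive}. A seminorm is \emph{monotone} if it is an increasing function of $\abs{x}$. A \emph{probability vector} is a vector $u\geq0$ in $c_{00}$ with $\sum u=1$, and $u(E)=\sum Eu$.

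\section{Probability vectors of different types are almost disjoint}\label{S:types}

We first recall Schlumprecht's norm \cite{S}, which serves only as an auxiliary tool. Put $\varphi(l)=\log_2(l+1)$. There is a monotone norm $\norm{\cdot}_S$ on $c_{00}$ such that
\begin{equation}\label{E:S}
\norm{x}_S=\max\Bigl\{\norm{x}_\infty,\ \sup_{l\geq2}\frac{\norm{x}_{S,l}}{\varphi(l)}\Bigr\},
\quad\text{where}\quad
\norm{x}_{S,l}=\sup\sum_{t=1}^l\norm{E_tx}_S,
\end{equation}
and the last supremum is over all intervals $E_1<\dots<E_l$, possibly empty. Let $\mathcal B$ be the set of all $f\geq 0$ in $c_{00}$ of norm at most one in the dual norm. By \eqref{E:S}, if $f_1<\dots<f_l$ belong to $\mathcal B$, then so does $(f_1+\dots+f_l)/\varphi(l)$.

\begin{defin}
A probability vector $u$ is \emph{$N$-flat} if there are $x\geq0$ and $f\in\mathcal B$, both supported in $\supp u$, such that $\norm{x}_{S,N}\leq4$ and $u(\{k: u(k)>x(k)f(k)\})\leq 1/N$.
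\end{defin}

An $N$-flat vector is clearly $N'$-flat for every $N'\leq N$.

\begin{lem}\label{L:flat}
For every $N\geq2$ there is $M$ with the following property. If $u_1<\dots<u_M$ are probability vectors, then $u_I=\frac1{\abs{I}}\sum_{i\in I}u_i$ is $N$-flat for some non-empty $I\subseteq\{1,\dots,M\}$.
\end{lem}

\begin{proof}
For a probability vector $u$, let $H(u)$ be the maximum of $\sum_{k\in\supp u}u(k)\log f(k)$ over the $f\in\mathcal B$ supported in $\supp u$. Let $f_u$ be a point where it is attained. Then $f_u>0$ on $\supp u$, and we put $x_u=u/f_u$ there. Differentiating along the segment from $f_u$ to another such $f$, we get $\sum fx_u\leq1$. Thus $\norm{x_u}_S\leq1$.

Choose $D$ with $\log\varphi(N^D)\leq D/(6N)$, and let $M=N^D$. For $0\leq d\leq D$ split $\{1,\dots,M\}$ into consecutive intervals of length $N^d$, and let $H_d$ be the mean of $H(u_I)$ over these intervals. Testing with $\sum_i f_{u_i}/\varphi(M)$ we see that $H_D\geq H_0-\log\varphi(M)$. Hence $H_d\geq H_{d-1}-1/(6N)$ for some $d\geq1$. It follows that some interval $I$ of length $N^d$, with its $N$ subintervals $J$ of length $N^{d-1}$, satisfies
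$$H(u_I)\geq\frac1N\sum_JH(u_J)-\frac1{6N}.$$
Let $f=f_{u_I}$, and define $h=f/f_{u_J}$ on $\supp u_J$. Then $\sum u_I\log h\geq-1/(6N)$ and $\sum u_Ih=\frac1N\sum_J\sum fx_{u_J}\leq1$. Therefore $\sum u_I(h-1-\log h)\leq1/(6N)$. The function $t-1-\log t$ is non-negative, and it exceeds $1/6$ for $t<1/2$. So $u_I(\{h<1/2\})\leq1/N$.

Where $h\geq1/2$ we have $u_I\leq xf$, with $x=\frac2N\sum_Jx_{u_J}$. Given $N$ successive intervals $E_t$, at most $2N$ of the vectors $E_tx_{u_J}$ are non-zero. Hence $\norm{x}_{S,N}\leq4$.
\end{proof}

Let $\alpha_0=0$. For $n\geq1$ let $\alpha_n$ be the supremum of $\norm{x_1+\dots+x_n}_S$ over all integers $0\leq q_0<q_1<\dots<q_n$ and all vectors $x_i$ such that
$$\supp x_i\subseteq(q_{i-1},q_i]\quad\text{and}\quad\norm{x_i}_{S,2^{q_{i-1}}}\leq4.$$
The next lemma is a weak form of the usual estimate for rapidly increasing sequences \cite{S,GM93}.

\begin{lem}\label{L:ris}
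$\lim_n\alpha_n/n=0$.
\end{lem}

\begin{proof}
Let $\alpha=\limsup\alpha_n/n\leq4$. Fix $\beta>\alpha$, a constant $C$ with $\alpha_m\leq\beta m+C$ for all $m$, and $l_0\geq2$. We estimate the terms of \eqref{E:S} for $x=x_1+\dots+x_n$ as above. First, $\norm{x}_\infty\leq4$.

Suppose that $2\leq l\leq l_0$. If $E_t$ meets $m_t$ of the intervals $(q_{i-1},q_i]$, then $\norm{E_tx}_S\leq\alpha_{m_t}$ and $\sum_tm_t\leq n+l$. So
$$\norm{x}_{S,l}/\varphi(l)\leq\bigl(\beta(n+l_0)+Cl_0\bigr)/\varphi(2).$$

Suppose that $l>l_0$. Each $x_i$ with $2^{q_{i-1}}\geq l$ contributes at most $4/\varphi(l_0)$ to $\norm{x}_{S,l}/\varphi(l)$. If there are other indices, let $i_0$ be the last of them. Then $x_{i_0}$ contributes at most $\norm{x_{i_0}}_S\leq4$, and the earlier vectors together contribute at most $4q_{i_0-1}/\varphi(l)\leq4$. The total is at most $8+4n/\varphi(l_0)$.

Thus $\alpha\leq\max\{\beta/\varphi(2),4/\varphi(l_0)\}$. Since $\varphi(2)>1$, letting $\beta\to\alpha$ and $l_0\to\infty$ gives $\alpha=0$.
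\end{proof}

Now let $(\eps_j)$ be any decreasing sequence of positive numbers. By Lemma~\ref{L:ris} there are integers $1=n_0<n_1<n_2<\dots$ such that
\begin{equation}\label{E:nj}
\frac1{n_j}+2n_{j-1}\sqrt{\frac{\alpha_{n_j}}{n_j}}\leq\frac{\eps_j}2\qquad(j\geq1).
\end{equation}

\begin{defin}
A probability vector is \emph{of type $j$} if it has the form $\frac1{n_j}\sum_{t=1}^{n_j}w_t$, where, for some integers $n_j=q_0<q_1<\dots<q_{n_j}$, each $w_t$ is a $2^{q_{t-1}}$-flat probability vector supported in $(q_{t-1},q_t]$. The set of these vectors is denoted by $\mathcal C_j$.
\end{defin}

Vectors of type $j$ vanish on $[1,j]$. In the following proposition it will be important that each of the two errors depends only on the type of its own vector.

\begin{prop}\label{P:sep}
If $j\neq l$, $w\in\mathcal C_j$ and $w'\in\mathcal C_l$, then there is a set $U$ with $w(U^c)\leq\eps_j$ and $w'(U)\leq\eps_l$.
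\end{prop}

\begin{proof}
The statement is symmetric, so let $j<l$. Put $n=n_l$ and $\gamma=2\sqrt{\alpha_n/n}$. Write $w'=\frac1n\sum_iw'_i$ as in the definition, and let $x_i,f_i$ witness the flatness of $w_i'$. Put $x=\frac1n\sum_ix_i$ and $f=\sum_if_i$. Then $\norm{x}_S\leq\alpha_n/n$, and $w'\leq xf$ outside a set of $w'$-measure at most $1/n$.

Write $w=\frac1{n_j}\sum_tw_t$, with the integers $q_t$ of the definition. Call $t$ late if $q_{t-1}\geq n$. For such $t$ the vector $w_t$ is $n$-flat, witnessed by $z$ and $g$, say. Since $\sum fz\leq\norm{z}_{S,n}\leq4$ and $\sum gx\leq\alpha_n/n$, the Cauchy--Schwarz inequality gives
$$\sum\min(xf,zg)\leq\sum\sqrt{(fz)(gx)}\leq\gamma.$$
So the set $U_t=\{zg>xf\}$ satisfies $\sum U_t(xf)\leq\gamma$ and $w_t(U_t^c)\leq\gamma+1/n$.

Let $U$ be the union of $[1,n]$ and of the sets $U_t$ for late $t$. Since $w'$ vanishes on $[1,n]$, we get $w'(U)\leq1/n+n_j\gamma\leq\eps_l/2$ by \eqref{E:nj}. With at most one exception, every $w_t$ either has a late index or is supported in $[1,n]$. Hence $w(U^c)\leq1/n_j+\gamma+1/n\leq\eps_j$.
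\end{proof}

\section{A space in which disjoint block sequences are incomparable}\label{S:space}

Fix numbers $1<p=p_1<p_2<\dots<s<2$, and put
$$\theta_j=\frac{p_j}{p_{j+1}},\qquad\delta_j=\frac1{p_j}-\frac1{p_{j+1}}.$$
Choose a decreasing positive sequence $(\eps_j)$ and an integer $L$ so that
\begin{equation}\label{E:par}
(j\eps_j)^{\delta_j}\leq1/j\quad\text{for all $j$,}\qquad L^{1/s-1/2}\geq800.
\end{equation}
In particular, $\eps_j^{\delta_j}\leq1/j$ and $\sqrt{\eps_j}\leq1/j$. Let $\mathcal C_j$ be the corresponding sets of Section~\ref{S:types}.

Fix an injection $\sigma$ which assigns to each $j\in\N$ and each non-empty finite set $A\subseteq\N$ an integer $\sigma(j,A)>\max\{j,\max A\}$. We call $j$ the \emph{parent} of $\sigma(j,A)$; an integer has at most one parent. A \emph{chain} is a sequence $(j_a,A_a)_{a=1}^l$ with $l\leq L$ and non-empty finite sets $A_a$, such that
$$\min A_a>j_a\quad(a\leq l)\qquad\text{and}\qquad j_{a+1}=\sigma(j_a,A_a)\quad(a<l).$$
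The pair $(j_a,A_a)$ is a \emph{member} of the chain, of \emph{type} $j_a$. The types increase along a chain, and $A_1<\dots<A_l$. Note also that, for every $Q$,
\begin{equation}\label{E:early}
\text{all members of type $\leq Q$, except the last one, have $A_a\subseteq[1,Q]$.}
\end{equation}

\begin{defin}
The norms $\norm{\cdot}_{(j)}$ and the seminorms $[\,\cdot\,]_j$ on $c_{00}$, $j\geq1$, are determined by the following rules.
\begin{enumerate}
\item[A)] $G_j$ is the set of all $g\geq0$ in $c_{00}$ such that $\sum g\abs{z}^{p_j}\leq\norm{z}_{(j)}^{p_j}$ for all $z\in c_{00}$.
\item[B)] $[x]_j=\sup_{w\in\mathcal C_j}[x]_{j,w}$, where
$$[x]_{j,w}=\sup_{g\in G_{j+1}}\Bigl(\sum w^{1-\theta_j}g^{\theta_j}\abs{x}^{p_j}\Bigr)^{1/p_j}.$$
\item[C)] $\mathcal N_j$ consists of the seminorms $x\mapsto\abs{x(k)}$, $k\in\N$, and of the seminorms
$$x\mapsto\frac1{10}\Bigl(\sum_{a=1}^l[A_ax]_{j_a}^s\Bigr)^{1/s},$$
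where $(j_a,A_a)_{a=1}^l$ is a chain with $j_1\geq j$.
\item[D)] $\norm{x}_{(j)}=\sup\bigl(\sum_t\Psi_t(E_tx)^2\bigr)^{1/2}$, where the supremum is over all finite families of pairwise disjoint sets $E_t$ and of seminorms $\Psi_t\in\mathcal N_j$.
\end{enumerate}
We put $\norm{\cdot}=\norm{\cdot}_{(1)}$ and let $X$ be the completion of $(c_{00},\norm{\cdot})$.
\end{defin}

These rules are not circular. Consider vectors $x$ supported in $[1,n]$. For $j\geq n$ we have $[x]_j=0$, so that $\norm{x}_{(j)}=\norm{x}_{\ell_2}$. In (B) only the restriction of $g$ to $\supp x$ matters, and by monotonicity the condition in (A) has to be tested only on vectors $z$ supported in $\supp g$. So $[x]_j$, and then $\norm{x}_{(j)}$, are defined for these $x$ by downward induction on $j$. They are finite by the estimate in Proposition~\ref{P:easy}(c) below.

\begin{thm}\label{T:main}
Let $x_n,y_n\in c_{00}$ be such that $\supp x_n\cap\supp y_n=\emptyset$ for all $n$, the vectors $x_n+y_n$ are successive, $\sup\norm{x_n}<\infty$ and $\inf\norm{y_n}>0$. Then there is no constant $C$ such that
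$$\Bignorm{\sum_n a_ny_n}\leq C\Bignorm{\sum_n a_nx_n}\qquad\text{for all }(a_n)\in c_{00}.$$
\end{thm}

We will find coefficients for which the combination of the $y_n$ follows a chain, while no chain can follow the combination of the $x_n$. The first vector then has norm of order at least $L^{1/s}$, and the second of order at most $L^{1/2}$. Repeating this step will prove the theorem.

We start with the elementary properties of the norms. Recall that a monotone seminorm $\Psi$ is \emph{$r$-convex} (with constant one) if $h\mapsto\Psi(\abs{h}^{1/r})^r$ is subadditive.

\begin{prop}\label{P:easy}
The following hold for every $j$.
\begin{enumerate}
\item[a)] $\norm{\cdot}_{(j)}$ is a monotone norm, $\norm{x}_{\ell_2}\leq\norm{x}_{(j+1)}\leq\norm{x}_{(j)}$, and $\sum_t\norm{E_tx}_{(j)}^2\leq\norm{x}_{(j)}^2$ for pairwise disjoint sets $E_t$.
\item[b)] $\norm{\cdot}_{(j)}$ is $p_j$-convex. For every $x$ there is $g\in G_j$, supported in $\supp x$, with $\sum g\abs{x}^{p_j}=\norm{x}_{(j)}^{p_j}$.
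\item[c)] $[Ex]_{j,w}\leq w(E)^{\delta_j}\norm{Ex}_{(j+1)}$ for every set $E$ and every $w\in\mathcal C_j$. In particular, $[x]_j\leq\norm{x}$.
\item[d)] If $g_n\in G_j$ are disjointly supported, $\lambda_n\geq0$ and $\sum_n\lambda_n=1$, then $\sum_n\lambda_n^{1-p_j/2}g_n\in G_j$ (all sums being finite).
\item[e)] If $x$ vanishes on $[1,j]$, then $\norm{x}_{(j+1)}\geq\frac9{10}\norm{x}$.
\end{enumerate}
\end{prop}

\begin{proof}
(a) This is immediate from (C) and (D).

(b) For $i\geq j$ the seminorm $[\,\cdot\,]_i$ is a supremum of weighted $\ell_{p_i}$-seminorms, so it is $p_j$-convex. This property is preserved by restrictions, by suprema, and by $\ell_r$-sums with $r\geq p_j$. Hence $\norm{\cdot}_{(j)}$ has it. The vector $g$ is obtained from the Hahn--Banach theorem, applied to the monotone norm $h\mapsto\norm{\abs{h}^{1/p_j}}_{(j)}^{p_j}$ at the point $\abs{x}^{p_j}$.

(c) For $g\in G_{j+1}$, H\"older's inequality gives
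$$\sum E\bigl(w^{1-\theta_j}(g\abs{x}^{p_{j+1}})^{\theta_j}\bigr)\leq w(E)^{1-\theta_j}\norm{Ex}_{(j+1)}^{p_j},$$
and $(1-\theta_j)/p_j=\delta_j$.

(d) Let $E_n=\supp g_n$. By H\"older's inequality and (a),
$$\sum_n\lambda_n^{1-p_j/2}\norm{E_nz}_{(j)}^{p_j}\leq\Bigl(\sum_n\norm{E_nz}^2_{(j)}\Bigr)^{p_j/2}\leq\norm{z}_{(j)}^{p_j}.$$

(e) By \eqref{E:early}, at most one member of type $\leq j$ of a chain meets $\supp x$. The members of type $>j$, if any, again form a chain. So for each $\Psi\in\mathcal N_1$ there is $\Psi'\in\mathcal N_{j+1}$ with $\Psi(Ex)\leq\Psi'(Ex)+\frac1{10}\norm{Ex}$ for all $E$. Now (D), Minkowski's inequality and (a) give $\norm{x}\leq\norm{x}_{(j+1)}+\frac1{10}\norm{x}$.
\end{proof}

Thus $(e_k)$ is a $1$-unconditional basis of $X$. Since $X$ is $p$-convex and satisfies a lower $2$-estimate, it is superreflexive \cite[Theorems 1.f.1 and 1.f.7]{LT}.

The next lemma says that a vector is seen by only boundedly many types. It is here, and in Lemma~\ref{L:pair}, that we need the gaps $\delta_j$ between the exponents.

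\begin{lem}\label{L:few}
For every $\eta>0$ there is $D$ such that, whenever $\norm{x}\leq1$, we have $[x]_j>\eta$ for at most $D$ values of $j$.
\end{lem}

\begin{proof}
Fix an integer $d>\max\{4/\eta^2,2/\eta\}$. Suppose that there are distinct $j_1,\dots,j_d\geq d$ and $w_a\in\mathcal C_{j_a}$ with $[x]_{j_a,w_a}>\eta$. By Proposition~\ref{P:sep} there are sets $U_{ab}$, $a\neq b$, with $U_{ba}=U_{ab}^c$ and $w_a(U_{ab}^c)\leq\eps_{j_a}$. The sets $U_a=\bigcap_{b\neq a}U_{ab}$ are pairwise disjoint, and $w_a(U_a^c)\leq j_a\eps_{j_a}$. By Proposition~\ref{P:easy}(c) and \eqref{E:par},
$$\eta<[U_ax]_{j_a,w_a}+[U_a^cx]_{j_a,w_a}\leq\norm{U_ax}+1/j_a\leq\norm{U_ax}+\eta/2.$$
Hence $1\geq\sum_a\norm{U_ax}^2\geq d\eta^2/4>1$, which is absurd. So $D=2d$ will do.
\end{proof}

We now isolate a situation in which chains do no harm.

\begin{defin}\label{D:ind}
Let $z_1<\dots<z_N$ be non-zero vectors in $c_{00}$, and put
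$$\eta_i=\frac1{LN}\min\{\abs{z_i(k)}:k\in\supp z_i\}.$$
We call these vectors \emph{unlinked} if for each $i<N$ there is an integer $Q_i$, with $\max\supp z_i\leq Q_i<\min\supp z_{i+1}$, which has the following property. For every chain $(j_a,A_a)$ there are indices $a_0$ and $b>i$ such that
$$[A_az_l]_{j_a}\leq\eta_i\qquad\text{whenever $j_a>Q_i$, $a\neq a_0$, $l>i$ and $l\neq b$.}$$
\end{defin}

\begin{lem}\label{L:upper}
If $z_1<\dots<z_N$ are unlinked and $z=z_1+\dots+z_N$, then
$$\norm{Uz}^2\leq4\sum_{l=1}^N\norm{Uz_l}^2\qquad\text{for every }U\subseteq\N.$$
\end{lem}

\begin{proof}
We claim that for every $\Psi\in\mathcal N_1$ and every set $E$,
\begin{equation}\label{E:one}
\Psi(Ez)\leq\frac32\Bigl(\sum_l\norm{Ez_l}^2\Bigr)^{1/2}+\frac15\norm{Ez}.
\end{equation}
Since $\Psi\leq\norm{\cdot}$, this is clear if $E$ meets the support of at most one $z_l$. It is also clear if $\Psi$ is a coordinate seminorm.

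So let $\Psi$ come from a chain, and let $i<N$ be the first index with $Ez_i\neq0$. Take $a_0$ and $b$ as in Definition~\ref{D:ind}, and write $Ez=Ez_i+Ez_b+r$. The vector $r$ vanishes on $[1,Q_i]$. By \eqref{E:early}, at most one member of type $\leq Q_i$ meets its support. For this member and for the member $a_0$ we use $[A_ar]_{j_a}\leq\norm{Ez}$. For all other members $[A_ar]_{j_a}\leq N\eta_i$. As $LN\eta_i\leq\norm{Ez_i}$, it follows that
$$\Psi(Ez)\leq\norm{Ez_i}+\norm{Ez_b}+\tfrac1{10}\bigl(2\norm{Ez}+\norm{Ez_i}\bigr).$$
This gives \eqref{E:one}, because $(11/10)^2+1<(3/2)^2$.

Apply \eqref{E:one} to the sets $E_t\cap U$ and the seminorms $\Psi_t$ in (D). By Minkowski's inequality and Proposition~\ref{P:easy}(a),
$$\norm{Uz}\leq\frac32\Bigl(\sum_l\norm{Uz_l}^2\Bigr)^{1/2}+\frac15\norm{Uz},$$
and the lemma follows.
\end{proof}

\begin{lem}\label{L:select}
For every $N$, every bounded sequence of successive non-zero vectors has $N$ unlinked terms.
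\end{lem}

\begin{proof}
Let $(v_n)$ be the sequence. We choose the terms $z_i$ one by one, each from an infinite set of indices left over from the previous step. Suppose that $z_i$ has been chosen, with $i<N$. This determines $\eta_i$.

For each remaining $n$, let $\mathcal D_n$ consist of all $j$ with $[v_n]_j>\eta_i$, together with their parents, the parents of these, and so on for $L$ generations. By Lemma~\ref{L:few} the sets $\mathcal D_n$ have bounded cardinality. By the $\Delta$-system lemma we may pass to an infinite set of indices on which $\mathcal D_n\cap\mathcal D_{n'}$ is the same set $\mathcal D$ for all $n\neq n'$. Choose $Q_i$ larger than all elements of $\mathcal D\cup\supp z_i$, and retain only those $n$ for which $v_n$ vanishes on $[1,Q_i]$.

Consider a chain. Suppose that $[v_n]_{j_a}>\eta_i$ and $[v_{n'}]_{j_{a'}}>\eta_i$, where $n,n'$ were retained, $a\leq a'$ and $j_a>Q_i$. Then $j_a\in\mathcal D_n\cap\mathcal D_{n'}$ and $j_a\notin\mathcal D$, so that $n=n'$. Thus there is at most one retained $n$ such that $[v_n]_{j_a}>\eta_i$ for some member of type $j_a>Q_i$. All later terms are chosen among the retained ones, so the condition of Definition~\ref{D:ind} holds for $i$.
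\end{proof}

We come to the key step in the proof of Theorem~\ref{T:main}.

\begin{lem}\label{L:pair}
Let $(x_n)$ and $(y_n)$ be as in Theorem~\ref{T:main}, with $\norm{y_n}=1$ and $0<\norm{x_n}\leq\kappa$. For all $j$ and $Q$ there is $(a_n)\in c_{00}$ such that $\hat x=\sum_n a_nx_n$ and $\hat y=\sum_n a_ny_n$ are non-zero, vanish on $[1,Q]$, and satisfy
$$[\hat y]_j\geq\frac25,\qquad\norm{\hat x}\leq8\kappa,\qquad[\hat x]_i\leq8\kappa\Bigl(\frac1i+\frac1j\Bigr)\quad\text{for all }i\neq j.$$
\end{lem}

\begin{proof}
We may assume that all $x_n$ and $y_n$ vanish on $[1,\max\{Q,n_j\}]$. Put $r=p_{j+1}$. By Proposition~\ref{P:easy}(b) there are $h_n\in G_1$ and $g_n\in G_{j+1}$, supported in $\supp x_n$ and $\supp y_n$ respectively, such that
$$u_n=\frac{h_n\abs{x_n}^p}{\norm{x_n}^p}\qquad\text{and}\qquad v_n=\frac{g_n\abs{y_n}^r}{\norm{y_n}_{(j+1)}^r}$$
are probability vectors. The vectors $w_n=(u_n+v_n)/2$ are successive probability vectors. For every set $U$ we have $\norm{U^cx_n}^p\geq(1-u_n(U))\norm{x_n}^p$. So by Proposition~\ref{P:easy}(a),
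\begin{equation}\label{E:control}
\norm{Ux_n}^2\leq\bigl(1-(1-u_n(U))^{2/p}\bigr)\norm{x_n}^2\leq2\kappa^2u_n(U)\leq4\kappa^2w_n(U).
\end{equation}

We average twice. First we construct integers $n_j=q_0<q_1<\dots$ and finite sets of indices $I_1<I_2<\dots$. Given $q_{t-1}$, let $M$ correspond to $N=2^{q_{t-1}}$ in Lemma~\ref{L:flat}. By Lemma~\ref{L:select} there are $M$ unlinked vectors $x_n$ for which $x_n+y_n$ vanishes on $[1,q_{t-1}]$. Among their indices we find a set $I_t$ such that $\bar w_t=\frac1{\abs{I_t}}\sum_{n\in I_t}w_n$ is $2^{q_{t-1}}$-flat. Let $q_t$ be the maximum of the supports of $x_n+y_n$, $n\in I_t$. By Lemma~\ref{L:upper} and \eqref{E:control}, the vector $\bar x_t=\abs{I_t}^{-1/2}\sum_{n\in I_t}x_n$ satisfies
$$\norm{U\bar x_t}^2\leq16\kappa^2\bar w_t(U)\qquad\text{for every }U.$$

In particular, the sequence $(\bar x_t)$ is bounded. Choose a set $J$ of $n_j$ indices such that the vectors $\bar x_t$, $t\in J$, are unlinked. Put $\lambda_n=1/(n_j\abs{I_t})$ if $n\in I_t$ and $t\in J$, and $\lambda_n=0$ otherwise. Let $a_n=\sqrt{\lambda_n}$. The vector
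$$w=\sum_n\lambda_nw_n=\frac1{n_j}\sum_{t\in J}\bar w_t$$
is of type $j$, and $\hat x=n_j^{-1/2}\sum_{t\in J}\bar x_t$. By Lemma~\ref{L:upper},
\begin{equation}\label{E:control2}
\norm{U\hat x}\leq8\kappa\sqrt{w(U)}\qquad\text{for every }U.
\end{equation}
In particular, $\norm{\hat x}\leq8\kappa$. If $i\neq j$ and $w'\in\mathcal C_i$, take $U$ with $w(U^c)\leq\eps_j$ and $w'(U)\leq\eps_i$. By Proposition~\ref{P:easy}(c), \eqref{E:control2} and \eqref{E:par},
$$[\hat x]_{i,w'}\leq\eps_i^{\delta_i}\norm{\hat x}+\norm{U^c\hat x}\leq8\kappa\Bigl(\frac1i+\frac1j\Bigr).$$

It remains to estimate $[\hat y]_j$. Put $v=\sum_n\lambda_nv_n$ and $g=\sum_n\lambda_n^{1-r/2}g_n$. By Proposition~\ref{P:easy}(d) and (e), we have $g\in G_{j+1}$ and $g\abs{\hat y}^r\geq(9/10)^rv$. Also $w\geq v/2$. Therefore
$$[\hat y]_j^{p_j}\geq\sum w^{1-\theta_j}\bigl(g\abs{\hat y}^r\bigr)^{\theta_j}\geq\frac12\Bigl(\frac9{10}\Bigr)^{p_j},$$
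so that $[\hat y]_j\geq9/20$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:main}]
If some $x_n$ is zero, there is nothing to prove. Otherwise, after rescaling each pair, we may assume that $\norm{y_n}=1$ and $0<\norm{x_n}\leq\kappa$. It suffices to find, for every $Q$, non-zero vectors $x=\sum_n a_nx_n$ and $y=\sum_n a_ny_n$ which vanish on $[1,Q]$ and satisfy $\norm{x}\leq\frac\kappa2\norm{y}$. Indeed, a sequence of such pairs, suitably normalized, satisfies the same assumptions with $\kappa/2$ in place of $\kappa$, and the step can be repeated as often as we wish.

We construct a chain $(j_i,A_i)_{i=1}^L$ and vectors $\hat x_i,\hat y_i$, starting with $j_1=1$. Given $j_i$, let $\hat x_i$ and $\hat y_i$ be provided by Lemma~\ref{L:pair} for the type $j_i$, vanishing on $[1,\max\{Q,j_i\}]$. Let $\eta_i$ be defined as in Definition~\ref{D:ind}, for $z_i=\hat x_i$ and $N=L$. Choose $Q_i>\max\supp(\hat x_i+\hat y_i)$ so large that $16\kappa/Q_i\leq\eta_i$, and put
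$$A_i=\supp\hat y_i\cup\{Q_i\},\qquad j_{i+1}=\sigma(j_i,A_i).$$
Then $j_{i+1}>Q_i$. Let $x=\sum_{i=1}^L\hat x_i$ and $y=\sum_{i=1}^L\hat y_i$. We have $A_iy=\hat y_i$ and $A_ix=0$ for all $i$. The seminorm of this chain shows that
$$\norm{y}\geq\frac1{10}\cdot\frac25\,L^{1/s}=\frac{L^{1/s}}{25}.$$

We claim that $\hat x_1,\dots,\hat x_L$ are unlinked, with the integers $Q_i$. Fix $i<L$ and an arbitrary chain $(k_a,B_a)$. If $k_a>Q_i$ and $k_a\notin\{j_1,\dots,j_L\}$, then for every $l>i$,
$$[B_a\hat x_l]_{k_a}\leq8\kappa\Bigl(\frac1{k_a}+\frac1{j_l}\Bigr)\leq\frac{16\kappa}{Q_i}\leq\eta_i.$$
Suppose now that $a<a'$, $k_a=j_l$ and $k_{a'}=j_{l'}$. Passing repeatedly to parents from $k_{a'}=j_{l'}$, we see that $k_{a+1}=j_{l+1}$. Since $\sigma$ is injective, $B_a=A_l$, and so $B_ax=0$. Thus, among the members whose type lies in $\{j_1,\dots,j_L\}$, only the last one can meet $\supp x$. Taking it as $a_0$ proves the claim.

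By Lemma~\ref{L:upper}, $\norm{x}\leq16\kappa L^{1/2}$. So by \eqref{E:par},
$$\norm{x}\leq400\,\kappa L^{1/2-1/s}\norm{y}\leq\frac\kappa2\norm{y}.\qedhere$$
\end{proof}

\section{Every operator on $X$ is diagonal plus compact}

Let $Y$ be a closed subspace of $X$. For a bounded operator $T\colon Y\to X$ put
$$\nu(T)=\sup\Bigl\{\limsup_n\norm{Ty_n}:\ (y_n)\text{ is weakly null in the unit ball of }Y\Bigr\}.$$
This is a seminorm, and it is submultiplicative on the algebra of operators from $Y$ to $Y$. The following lemma says that along a weakly null sequence every operator acts by multiplication.

\begin{lem}\label{L:mult}
Let $T\colon Y\to X$ be bounded and let $(y_n)$ be weakly null in $Y$. Then there are $d_n\in\ell_\infty$ with $\norm{d_n}_\infty\leq\nu(T)$ and $\norm{Ty_n-d_ny_n}\to0$.
\end{lem}

\begin{proof}
It is enough to show that
\begin{equation}\label{E:dom}
\norm{(\abs{Ty_n}-C\abs{y_n})_+}\to0
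\end{equation}
for every $C>\nu(T)$. Indeed, since $(y_n)$ is bounded, \eqref{E:dom} then holds for $C=\nu(T)$ as well. We can take for $d_n$ the quotient $Ty_n/y_n$, truncated at modulus $\nu(T)$, with $d_n(k)=0$ where $y_n(k)=0$.

Suppose that \eqref{E:dom} fails, and fix $\nu(T)<C'<C$. Let $Y_m$ consist of the vectors of $Y$ which vanish on $[1,m]$. A bounded sequence in $X$ which tends to zero coordinatewise is weakly null, because $X$ is reflexive. So there is $m$ with $\norm{Ty}\leq C'\norm{y}$ for all $y\in Y_m$. As $Y_m$ has finite codimension in $Y$, the distance from $y_n$ to $Y_m$ tends to zero. Hence we may assume that $y_n\in Y_m$ and that the norms in \eqref{E:dom} are at least $2\delta$, for some $\delta>0$.

Choose $0<\gamma\leq\delta$ with $\rho=C'/C+(1+C')\gamma/\delta<1$. After passing to a subsequence, there are finite intervals $I_1<I_2<\dots$ such that
$$\norm{y_n-I_ny_n}+\norm{Ty_n-I_nTy_n}\leq2^{-n}\gamma.$$
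Put
$$B_n=\{k\in I_n:\abs{(Ty_n)(k)}>C\abs{y_n(k)}\},\qquad x_n'=(I_n\setminus B_n)y_n,\qquad y_n'=B_nTy_n.$$
Then $\norm{y_n'}\geq\delta$, and these vectors satisfy the assumptions of Theorem~\ref{T:main}. Given $(a_n)\in c_{00}$, let $x'=\sum_na_nx_n'$ and $y'=\sum_na_ny'_n$. We have $\max\abs{a_n}\leq\norm{y'}/\delta$ and $\abs{B_ny_n}\leq\abs{y_n'}/C$. Therefore
\begin{align*}
\norm{y'}&\leq\Bignorm{\sum_na_nI_nTy_n}\leq\Bignorm{T\sum_na_ny_n}+\frac\gamma\delta\norm{y'}\\
&\leq C'\Bignorm{\sum_na_nI_ny_n}+(1+C')\frac\gamma\delta\norm{y'}\leq C'\norm{x'}+\rho\norm{y'}.
\end{align*}
This contradicts Theorem~\ref{T:main}.
\end{proof}

\begin{thm}\label{T:diag}
Every bounded operator on $X$ is the sum of a diagonal operator and a compact operator. The Calkin algebra of $X$ is isometrically isomorphic to $\ell_\infty/c_0$.
\end{thm}

\begin{proof}
Let $T$ be bounded, and let $D$ be the diagonal operator with entries $d(k)=(Te_k)(k)$. Since the basis is $1$-unconditional, $D$ is bounded. Suppose that $R=T-D$ is not compact. Then there are $\delta>0$ and successive unit vectors $x_n$ with $\norm{Rx_n}\geq\delta$.

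Let $A$ be a uniformly distributed random subset of $\supp x_n$. Since $R$ has zero diagonal, the expectation of $A^cR(Ax_n)$ equals $\frac14Rx_n$ on $\supp x_n$ and $\frac12Rx_n$ elsewhere. So there is $A_n\subseteq\supp x_n$ with $\norm{A_n^cR(A_nx_n)}\geq\delta/4$. But the sequence $(A_nx_n)$ is weakly null, and Lemma~\ref{L:mult} implies that $\norm{A_n^cR(A_nx_n)}\to0$. Hence $R$ is compact.

Finally, the basis is $1$-unconditional and weakly null, so
\begin{equation}\label{E:ess}
\nu(T)=\inf\{\norm{T-K}:K\text{ compact}\}=\limsup_k\abs{d(k)}.
\end{equation}
This proves the second assertion.
\end{proof}

\section{Operators on the real space $X$ have invariant subspaces}\label{S:inv}

Recall that a closed subspace is \emph{hyperinvariant} for $T$ if it is invariant under all operators that commute with $T$.

\begin{thm}\label{T:real}
Let the scalars be real, and let $Y$ be an infinite-dimensional closed subspace of $X$. Then every bounded operator on $Y$ which is not a multiple of the identity has a non-trivial hyperinvariant subspace. In particular, $X$ and all its infinite-dimensional closed subspaces have the invariant subspace property.
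\end{thm}

For an operator $T$ on $Y$, let $\mathcal A$ be its commutant, and put
$$\mathcal K=\{A\in\mathcal A:\nu(A)\leq1\}.$$
The set $\mathcal K$ is convex, symmetric and closed under products, it contains $I$, and it spans $\mathcal A$. The next lemma is valid over both fields. It is Lomonosov's argument from \cite{L}, and we include the proof.

\begin{lem}\label{L:lom}
Either $T$ has a non-zero finite-dimensional invariant subspace, or there is $x_0\neq0$ such that $\mathcal Kx_0$ is not dense in $Y$.
\end{lem}

\begin{proof}
Suppose that $\mathcal Kz$ is dense for all $z\neq0$. Fix $y_0\in Y$ of norm $2$, and let $B$ be the closed ball of radius $1$ about $y_0$. It is compact and metrizable in the weak topology. For $z\in B$ choose $A_z\in\frac18\mathcal K$ with $\norm{A_zz-y_0}<1/2$. If $y_n\in B$ tends weakly to $z$, then $\limsup\norm{A_z(y_n-z)}\leq1/4$. So $A_z$ maps a relatively weakly open neighborhood of $z$ in $B$ into $B$.

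Cover $B$ by finitely many of these neighborhoods, with operators $A_i$, and take a subordinate partition of unity $(\phi_i)$. The map $y\mapsto\sum_i\phi_i(y)A_iy$ is weakly continuous from $B$ to $B$. By the Schauder--Tychonoff theorem it has a fixed point. Thus $\ker(I-A)\neq\{0\}$ for some $A\in\frac18\mathcal K$. This kernel is invariant under $T$. It is finite-dimensional, since otherwise it would contain a weakly null sequence of unit vectors, and then $\nu(A)\geq1$.
\end{proof}

Real scalars enter through the following lemma.

\begin{lem}\label{L:cone}
Let the scalars be real.
\begin{enumerate}
\item[a)] The convex cone $\mathcal P=\{\lambda(I-A):\lambda\geq0,\ A\in\mathcal K\}$ is closed under products.
\item[b)] No bounded operator $J$ on $Y$ satisfies $J^2=-I$.
\end{enumerate}
\end{lem}

\begin{proof}
We write $o(1)$ for sequences which tend to zero in norm.

(a) Let $A,B\in\mathcal K$, and let $(y_n)$ be weakly null in the unit ball of $Y$. Apply Lemma~\ref{L:mult} to $B$ and $(y_n)$, and then to $A$ and $((I-B)y_n)$. We obtain
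$$(I-A)(I-B)y_n=a_nb_ny_n+o(1),$$
where the sequences $a_n,b_n$ take values in $[0,2]$. Since $\abs{1-\frac12a_nb_n}\leq1$, it follows that $I-\frac12(I-A)(I-B)\in\mathcal K$. Hence $(I-A)(I-B)\in\mathcal P$.

(b) Suppose that $J^2=-I$, and put $\nu=\nu(J)$; then $\nu\geq1$. Take a weakly null sequence of unit vectors $y_n\in Y$, and write $Jy_n=d_ny_n+o(1)$, where $d_n$ takes values in $[-\nu,\nu]$. Fix $\mu\in[-\nu,\nu]$. By Lemma~\ref{L:mult}, applied to $-(J+\mu I)$,
$$(1+\mu^2)y_n=-(J+\mu I)(J-\mu I)y_n=d_n'(d_n-\mu)y_n+o(1),$$
where $\norm{d_n'}_\infty\leq2\nu$. On the set $E_n=\{k:\abs{d_n(k)-\mu}\leq1/(4\nu)\}$ we have $\abs{d_n'(d_n-\mu)}\leq1/2$, and therefore $\norm{E_ny_n}\to0$. Finitely many values of $\mu$, independent of $n$, suffice to cover $\N$ by such sets. So $\norm{y_n}\to0$, a contradiction.
\end{proof}

We also need the Bishop--Phelps theorem \cite{BP}: if $C$ is a closed convex subset of a real Banach space, then the points of $C$ at which some non-zero functional attains its maximum over $C$ are dense in the boundary of $C$.

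\begin{proof}[Proof of Theorem~\ref{T:real}]
Let $T$ be non-scalar. Suppose first that $T$ has a non-zero finite-dimensional invariant subspace. Then $\ker P(T)\neq\{0\}$ for some irreducible real polynomial $P$, and this kernel is hyperinvariant. If it were equal to $Y$, then $P$ would be quadratic, and a real linear combination $J$ of $T$ and $I$ would satisfy $J^2=-I$. This is excluded by Lemma~\ref{L:cone}(b).

By Lemma~\ref{L:lom} we may now assume that the closure $W$ of $\mathcal Kx_0$ is not all of $Y$, for some $x_0\neq0$. It suffices to find $z\neq0$ in $Y$ and $z^*\neq0$ in $Y^*$ with $z^*(\mathcal Az)=\{0\}$, for then the closure of $\mathcal Az$ is the required subspace.

The set $W$ is convex and symmetric, and $\mathcal KW\subseteq W$. By the Bishop--Phelps theorem, some $x^*\neq0$ attains its maximum over $W$ at a point $x$. If $x=0$, then $x^*$ vanishes on $W$, hence on $\mathcal Ax_0$, and we are done. So let $x\neq0$. We have $x^*(Ax)\leq x^*(x)$ for all $A\in\mathcal K$, which means that $x^*\geq0$ on $\mathcal Px$.

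Let $C$ be the closure of $\mathcal Px$. It is a convex cone which contains $x$ and is different from $Y$. By Lemma~\ref{L:cone}(a), $\mathcal PC\subseteq C$. Since $Y\setminus\{0\}$ is connected, $C$ has a non-zero boundary point. Using the Bishop--Phelps theorem again, we find $z\neq0$ in $C$ and $z^*\neq0$ which attains its minimum over $C$ at $z$. As $C$ is a cone, $z^*\geq0$ on $C$ and $z^*(z)=0$.

If $A\in\mathcal K$, then $I\pm A\in\mathcal P$, and so
$$0\leq z^*\bigl((I\pm A)z\bigr)=\pm z^*(Az).$$
Hence $z^*$ vanishes on $\mathcal Kz$, and therefore on $\mathcal Az$.
\end{proof}

\begin{remark}
It follows that, in the real case, every commuting family of operators on $Y$ has a common non-trivial closed invariant subspace.
\end{remark}

For complex scalars we obtain the following weaker conclusion.

\begin{thm}\label{T:complex}
Let the scalars be complex. Then every bounded operator $T$ on $X$ has a closed invariant subset other than $\emptyset$, $\{0\}$ and $X$.
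\end{thm}

\begin{proof}
We need a non-zero vector whose orbit is not dense. If $\nu(T)\leq1$, then all powers of $T$ belong to $\mathcal K$, and either alternative of Lemma~\ref{L:lom} provides such a vector. If $\nu(T)>1$, then Theorem~\ref{T:diag} and \eqref{E:ess} give $\norm{T^n}\geq\nu(T^n)=\nu(T)^n$. Thus $\sum_n\norm{T^n}^{-1}<\infty$. By a theorem of V.~M\"uller and J.~Vr\v sovsk\'y \cite{MV}, this condition implies that $\norm{T^nx}\to\infty$ for some $x$. The orbit of this $x$ is not dense.
\end{proof}

{\footnotesize
\begin{thebibliography}{99}

\bibitem{AS} G.~Androulakis and Th.~Schlumprecht, Strictly singular, non-compact operators exist on the space of Gowers and Maurey, J. London Math. Soc. 64 (2001), 655--674.

\bibitem{AH} S.~A.~Argyros and R.~G.~Haydon, A hereditarily indecomposable $\mathcal L_\infty$-space that solves the scalar-plus-compact problem, Acta Math. 206 (2011), 1--54.

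\bibitem{AM} S.~A.~Argyros and P.~Motakis, A reflexive hereditarily indecomposable space with the hereditary invariant subspace property, Proc. London Math. Soc. 108 (2014), 1381--1416.

\bibitem{AG} A.~Atzmon and G.~Godefroy, An application of the smooth variational principle to the existence of nontrivial invariant subspaces, C. R. Acad. Sci. Paris 332 (2001), 151--156.

\bibitem{AGK} A.~Atzmon, G.~Godefroy and N.~J.~Kalton, Exposed points and the invariant subspace problem, Positivity 8 (2004), 101--107.

\bibitem{B} C.~Badea, Quasinilpotent and quasidiagonal operators without invariant subspaces on real and complex Hilbert spaces, arXiv:2612.11974.

\bibitem{BCNV} C.~Badea, F.~Calderaro, W.~Noor and L.~Viana Reis, Invariant convex sets for operators without non-trivial invariant subspaces, arXiv:2612.15738.

\bibitem{BP} E.~Bishop and R.~R.~Phelps, The support functionals of a convex set, Proc. Sympos. Pure Math. 7 (1963), 27--35.

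\bibitem{C} Claude (Anthropic), preprint on the invariant subspace problem for Hilbert space, December 2026. The construction is presented in \cite{B}.

\bibitem{E} P.~Enflo, On the invariant subspace problem for Banach spaces, Acta Math. 158 (1987), 213--313.

\bibitem{G} W.~T.~Gowers, A solution to Banach's hyperplane problem, Bull. London Math. Soc. 26 (1994), 523--530.

\bibitem{GM93} W.~T.~Gowers and B.~Maurey, The unconditional basic sequence problem, J. Amer. Math. Soc. 6 (1993), 851--874.

\bibitem{GM97} W.~T.~Gowers and B.~Maurey, Banach spaces with small spaces of operators, Math. Ann. 307 (1997), 543--568.

\bibitem{LT} J.~Lindenstrauss and L.~Tzafriri, Classical Banach Spaces II, Springer, 1979.

\bibitem{L} V.~Lomonosov, An extension of Burnside's theorem to infinite-dimensional spaces, Israel J. Math. 75 (1991), 329--339.

\bibitem{MG} D.~Mathur and D.~Gupta, Quasinilpotent counterexamples to the invariant subspace problem on reflexive $L^p$ spaces, arXiv:2612.12033.

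\bibitem{M} B.~Maurey, A remark about distortion, Oper. Theory Adv. Appl. 77 (1995), 131--142.

\bibitem{MR} B.~Maurey and H.~P.~Rosenthal, Normalized weakly null sequence with no unconditional subsequence, Studia Math. 61 (1977), 77--98.

\bibitem{MV} V.~M\"uller and J.~Vr\v sovsk\'y, Orbits of linear operators tending to infinity, Rocky Mountain J. Math. 39 (2009), 219--230.

\bibitem{OS} E.~Odell and Th.~Schlumprecht, The distortion problem, Acta Math. 173 (1994), 259--281.

\bibitem{R85} C.~J.~Read, A solution to the invariant subspace problem on the space $\ell_1$, Bull. London Math. Soc. 17 (1985), 305--317.

\bibitem{R89} C.~J.~Read, The invariant subspace problem on some Banach spaces with separable dual, Proc. London Math. Soc. 58 (1989), 583--607.

\bibitem{R99} C.~J.~Read, Strictly singular operators and the invariant subspace problem, Studia Math. 132 (1999), 203--226.

\bibitem{S} Th.~Schlumprecht, An arbitrarily distortable Banach space, Israel J. Math. 76 (1991), 81--95.

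\bibitem{ST} Th.~Schlumprecht and V.~G.~Troitsky, On quasi-affine transforms of Read's operator, arXiv:math/0112010.

\bibitem{Si} A.~Simoni\v c, An extension of Lomonosov's techniques to non-compact operators, Trans. Amer. Math. Soc. 348 (1996), 975--995.

\end{thebibliography}
}

\end{document}
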